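\documentclass[preprint,1p]{elsarticle}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newdefinition{remark}{Remark}
\newproof{proof}{Proof}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\begin{frontmatter}

\title{Saddle points in Hilbert spaces and unstable soap films as limits of phase transition systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a critical point theorem in Hilbert spaces, in which the dilations used by Berestycki and Lions are replaced by a finite dimensional family of transformations. We then apply it to the system $\eps^2\Delta u=\nabla W(u)+\eps\nabla P(u)$, where $W:\R^m\to[0,\infty)$ has several wells. For every potential with equal surface tensions, we show that each nondegenerate soap film partition of a closed $3$-manifold, stable or not, with its triple lines and tetrahedral points, is a limit of solutions having the same Morse index. The same holds for triple junctions in every dimension, and for three-phase networks on surfaces with unequal surface tensions. No symmetry of $W$ is assumed, and nothing is assumed about its heteroclinic orbits or junction profiles. We also obtain finite energy solutions of vector field equations in $\R^d$ shaped like double, triple and quadruple bubbles.
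\end{abstract}

\end{frontmatter}

\section{Introduction}

This paper has two parts. The first is a critical point theorem in Hilbert spaces, modelled on the construction of ground states by Berestycki and Lions \cite{BL}. In the second we use it to prove that unstable soap films, singularities included, are limits of solutions of phase transition systems.

Let $0$ be a nondegenerate local minimum, but not a global one, of a potential $W:\R^m\to\R$ of moderate growth. Then, for $d\geq2$, the problem
\begin{equation}\label{ground}
\Delta u=\nabla W(u)\text{ in }\R^d,\qquad u\not\equiv0,\qquad \lim_{|x|\to\infty}u(x)=0,
\end{equation}
has a solution of least energy \cite{BL,BrL}, which is radial \cite{Maris}. Arkoudis and Smyrnelis \cite{AS1,AS2} carried this construction over to maps with values in a Hilbert space, and obtained solutions which converge at infinity to a one dimensional solution, such as a heteroclinic orbit. These ground states are unstable, and yet they are found by minimizing. The reason is that their instability comes from a change of the independent variable: for $d\geq3$, a ground state of \eqref{ground} minimizes the maximum over $\lambda>0$ of the energy of $u(\cdot/\lambda)$ (cf. \cite{JT}). Since systems have no comparison principle, it is natural to ask which other unstable solutions can be reached in this way.

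The main case of interest is that of a potential $W\geq0$ with finitely many zeros $a_0,\dots,a_N$. On a Riemannian manifold $M$ of dimension $d\geq 2$, consider the system
\begin{equation}\label{system}
\eps^2\Delta u=\nabla W(u)+\eps\nabla P(u),\qquad u:M\to\R^m,
\end{equation}
where $P$, which may be zero, tilts the wells. Its energy is
\begin{equation}\label{energy}
E_\eps(u)=\int_M\big(e_\eps(u)+P(u)\big),\qquad e_\eps(u)=\frac\eps2|\nabla u|^2+\frac1\eps W(u).
\end{equation}
By a theorem of Baldo \cite{Baldo}, $E_\eps$ $\Gamma$-converges to a weighted area $\mathcal E$, defined on the partitions of $M$ into $N+1$ phases. The critical points of $\mathcal E$ are networks, soap films and bubble clusters. To justify the description of \eqref{system} by these objects, one has two questions to answer. The first concerns the limits of arbitrary solutions; we refer to Bethuel \cite{Bethuel} and to \cite{DFWW} for the planar case. We address the converse:
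\begin{center}
\emph{is a given critical point of $\mathcal E$ a limit of solutions of \eqref{system}?}
\end{center}

For isolated local minimizers the answer is yes, by the method of Kohn and Sternberg \cite{KS}, which Sternberg and Ziemer \cite{SZ} applied to triple junctions. However, critical points are often unstable; this is always so when $M$ has positive Ricci curvature. For the scalar equation, Pacard and Ritor\'e \cite{PR} realized every smooth nondegenerate interface by gluing. For systems, gluing would require nondegenerate heteroclinic orbits and nondegenerate profiles at the junctions. For general potentials even the existence of a triple junction profile is recent \cite{AG,SS} (cf. \cite{BGS,Geng} for symmetric ones), and its nondegeneracy is not known. On the variational side, Flores, Padilla and Tonegawa \cite{FPT} found a solution of the three-well problem by linking, without identifying its limit. The general theorem of Jerrard and Sternberg \cite{JS} gives the convergence of critical values, but not of critical points. De Philippis and Pigati \cite{DP} overcame this difficulty for smooth submanifolds, in the case of the scalar Allen--Cahn, Ginzburg--Landau and abelian Higgs energies. For multiple well systems, the interfaces are singular, and limits of solutions may carry an energy that $\mathcal E$ does not see \cite{Bethuel,BLO}.

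Our results are the following. Theorem \ref{thB} applies to any number of wells, any surface tensions and any dimension, and involves no regularity of the interfaces. It states that a critical point of $\mathcal E$ which has $k$ unstable directions, and becomes a strict local minimizer once these are blocked, is a limit of solutions of Morse index $k$. Theorem \ref{thC} shows that this hypothesis follows from the usual nondegeneracy condition. In particular, \emph{when the surface tensions are equal, every nondegenerate soap film partition of a closed $3$-manifold is a limit of solutions of \eqref{system} with the same Morse index}. To our knowledge, no general result of this kind was available for unstable junctions, even in dimension two. In Theorem \ref{thD} we return to problem \eqref{ground}, and find nonradial solutions shaped like bubble clusters. Unlike those of \cite{Med,JL}, they do not rely on a symmetry of the nonlinearity.

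Let us describe the method. We choose diffeomorphisms $\Psi_\xi$ of $M$, with $\xi$ in a small ball $B\subset\R^k$, which move the partition along its unstable directions, and we minimize
\[
u\mapsto\max_{\xi\in B}E_\eps(u\circ\Psi_\xi^{-1})+K|\pi(u)|^2,
\]
where $\pi$ consists of finitely many moments of $u$. Since this is a minimization problem, no energy is lost as $\eps\to0$. It follows that the function of $\xi$ to be maximized is strictly concave. Its stationarity gives $k$ identities of Pohozaev type, which force the Lagrange multipliers to vanish. Thus the structure of the transition layers is never examined. Families of diffeomorphisms along which the area is concave were used by Marques and Neves \cite{MN} to bound the index of min-max hypersurfaces. Theorem \ref{thC} extends to singular partitions the strong minimax property of White \cite{White}, and uses the selection principle of \cite{CL,AFM}.

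Finally, we state the limits of these results. The restrictions on the dimension and the surface tensions in Theorem \ref{thC} come from the regularity theory of minimizing partitions, which we quote. The convergence we prove is that of the maps in $L^2$ and of their energy measures; we do not claim uniform convergence away from the interfaces.

\section{Existence of a critical point in Hilbert spaces}

Let $\mathcal H$ be a Hilbert space, $E\in C^2(\mathcal H)$, $\pi\in C^1(\mathcal H;\R^{k+l})$ with $k,l\geq0$, and $K>0$. Let $B$ be a closed ball of $\R^k$, and $(T_\xi)_{\xi\in B}$ a strongly continuous family of linear isomorphisms of $\mathcal H$, which need not be part of a group. We set
\[
G(u,\xi)=E(T_\xi u),\qquad J(u)=\max_{\xi\in B}G(u,\xi),
\]
and suppose that $G$ is of class $C^2$ on $F\times B$ for every finite dimensional subspace $F$. We consider a point $u\in\mathcal H$ with the following properties.
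\begin{itemize}
\item[(\textbf{H1})] $u$ is a local minimizer of $J+K|\pi|^2$.
\item[(\textbf{H2})] The Hessian of $G(u,\cdot)$ is negative definite on $B$, and the maximum of $G(u,\cdot)$ is attained at an interior point $\xi_0$. We write $T=T_{\xi_0}$ and $v=Tu$.
\item[(\textbf{H3})] The map $\xi\mapsto T_\xi u$ is differentiable at $\xi_0$, with partial derivatives $z_1,\dots,z_k$. For $k<\beta\leq k+l$, there are linear isomorphisms $S^\beta_t$ preserving $E$, with $S_0^\beta=I$, such that $z_\beta=\frac d{dt}S^\beta_tv|_{t=0}$ exists.
\item[(\textbf{H4})] The matrix $\big(D\pi_\alpha(u)T^{-1}z_\beta\big)_{1\leq\alpha,\beta\leq k+l}$ is invertible.
\end{itemize}

\begin{theorem}\label{thA}
If (\textbf{H1}) and (\textbf{H2}) hold, then
\begin{equation}\label{EL}
DE(v)Tw+2K\,\pi(u)\cdot D\pi(u)w=0,\qquad\forall w\in\mathcal H.
\end{equation}
If (\textbf{H1})--(\textbf{H4}) hold, then $v$ is a critical point of $E$ of Morse index $k$.
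\end{theorem}

\begin{proof}
Fix $w\in\mathcal H$. For small $t$, the function $G(u+tw,\cdot)$ is strictly concave. By the implicit function theorem, it attains its maximum at a point $\xi(t)$ which is $C^1$ in $t$, with $\xi(0)=\xi_0$. Thus
\begin{equation}\label{curve}
t\mapsto G(u+tw,\xi(t))+K|\pi(u+tw)|^2
\end{equation}
has a local minimum at $t=0$. Since $\nabla_\xi G(u,\xi_0)=0$, differentiation gives \eqref{EL}.

Assume now (\textbf{H3}) and (\textbf{H4}). We have $DE(v)z_\beta=0$ for every $\beta$: for $\beta\leq k$ because $\xi_0$ is a maximum point, and for $\beta>k$ by invariance. Taking $w=T^{-1}z_\beta$ in \eqref{EL}, we get $\pi(u)=0$ from (\textbf{H4}). Hence $DE(v)=0$, and
\begin{equation}\label{taylorE}
E(v+z)=E(v)+\tfrac12q(z)+o(\|z\|^2),\qquad q=D^2E(v).
\end{equation}
Applying this to $z=T_\xi u-v$, we see from (\textbf{H2}) that $q$ is negative definite on the $k$-dimensional space $Z_-=\operatorname{span}(z_1,\dots,z_k)$. The space $Z_0=\operatorname{span}(z_{k+1},\dots,z_{k+l})$ lies in the kernel of $q$, since each $S_t^\beta v$ is a critical point.

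It remains to check that $q(z)\geq0$ when $z$ is $q$-orthogonal to $Z_-$. By (\textbf{H4}), there is $w\in\ker D\pi(u)$ with $z-Tw\in Z_-+Z_0$. For this $w$ we have $|\pi(u+tw)|^2=o(t^2)$ and
\[
T_{\xi(t)}(u+tw)=v+ty+o(t),\qquad y=Tw+\sum_{\beta\leq k}\xi_\beta'(0)z_\beta.
\]
Therefore \eqref{curve} and \eqref{taylorE} give $q(y)\geq0$. Writing $y=z+z_-+z_0$, with $z_-\in Z_-$ and $z_0\in Z_0$, we conclude that $q(z)=q(y)-q(z_-)\geq0$. \qed
\end{proof}

\section{The solution corresponding to a stationary partition}

In this section $(M,g)$ is either a smooth compact manifold of dimension $d\geq2$, possibly with boundary, or the Euclidean space $\R^d$. On $\partial M$ we impose the Neumann condition, and all vector fields are tangent to $\partial M$. We assume that
\begin{subequations}\label{W}
\begin{gather}
W\in C^2(\R^m),\quad W\geq0,\quad W^{-1}(0)=\{a_0,\dots,a_N\},\quad P\in C^2_c(\R^m),\label{W1}\\
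D^2W\text{ is bounded, and }\liminf_{|u|\to\infty}W(u)/|u|^2>0,\label{W2}\\
\text{if $M=\R^d$: }a_0=0,\ D^2W(0)\text{ is positive definite, and $P=0$ near $0$.}\label{W3}
\end{gather}
\end{subequations}
Then $E_\eps$ is of class $C^2$ on $\mathcal H=H^1(M;\R^m)$. The surface tension $\sigma_{ij}>0$ is the infimum of $\int\sqrt{2W(\gamma)}\,|\gamma'|$ over the curves $\gamma$ joining $a_i$ to $a_j$.

A \emph{partition} is a map $\chi\in L^2(M;\{a_0,\dots,a_N\})$ whose phases $\Omega_i=\{\chi=a_i\}$ have finite perimeter. We denote by $\Sigma_{ij}$ the common reduced boundary of $\Omega_i$ and $\Omega_j$ in the interior of $M$, by $\nu=\nu_{ij}$ its unit normal pointing into $\Omega_j$, and by $\Sigma$ the union of the $\Sigma_{ij}$. With $A$ the $(d-1)$-dimensional Hausdorff measure, we set
\[
\mu=\sum_{i<j}\sigma_{ij}\,A|_{\Sigma_{ij}},\qquad \mathcal E(\chi)=\mu(M)+\int_MP(\chi).
\]
We say that $u_\eps\to\chi$ \emph{in energy} if $u_\eps\to\chi$ in $L^2$ and $E_\eps(u_\eps)\to\mathcal E(\chi)$. Baldo's theorem \cite{Baldo}, whose proof is local and applies to manifolds, states the following.
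\begin{itemize}
\item If $\int e_\eps(u_\eps)$ is bounded, a subsequence converges in $L^2_{loc}$ to a map $\chi$ with values in the wells, and $\mu(U)\leq\liminf\int_Ue_\eps(u_\eps)$ for every open set $U$.
\item Every partition with bounded support is a limit in energy of maps $w_\eps\in\mathcal H$.
\end{itemize}

Let $\Phi^X_t$ be the flow of a smooth compactly supported vector field $X$. The partition $\chi$ is \emph{stationary} if $\frac d{dt}\mathcal E(\chi\circ\Phi^X_{-t})|_{t=0}=0$ for every $X$. The second derivative is then given by the usual formula
\begin{equation}\label{Q}
Q(X)=\int\Big(\sum_r\langle\nabla_{\tau_r}X,\nu\rangle^2+\mathcal D(X)+O\big(|X|^2+|X||\nabla_\Sigma X|\big)\Big)d\mu,
\end{equation}
where $(\tau_r)$ is an orthonormal basis of $\nu^\perp$, $\nabla_\Sigma X=(\nabla_{\tau_r}X)_r$, and
\[
\mathcal D(X)=(\dv_\Sigma X)^2-\sum_{r,s}\langle\nabla_{\tau_r}X,\tau_s\rangle\langle\nabla_{\tau_s}X,\tau_r\rangle.
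\]
The last term in \eqref{Q} is a quadratic form in $(X,\nabla_\Sigma X)$, due to $P$ and to the curvature of $M$. If $\partial M\neq\emptyset$, one has to add a term depending only on $X|_{\partial M}$. Notice that $\nabla_\nu X$ does not appear.

\subsection{Saddle partitions}

Given $\psi_1,\dots,\psi_{k+l}\in C_c^\infty(M\times\R^m)$, we define the moments
\[
\pi_\alpha(u)=\int_M\big(\psi_\alpha(x,u(x))-\psi_\alpha(x,\chi(x))\big)dx,
\]
whose first variations at $\chi$ are
\[
\ell_\alpha(X)=\sum_{i<j}\int_{\Sigma_{ij}}\big(\psi_\alpha(x,a_i)-\psi_\alpha(x,a_j)\big)\langle X,\nu_{ij}\rangle\,dA.
\]
We call a stationary partition $\chi$ with bounded support a \emph{saddle of index $k$} if, for some $l\geq0$, there are such functions $\psi_\alpha$, smooth compactly supported fields $X_1,\dots,X_k$, Killing fields $X_{k+1},\dots,X_{k+l}$, and $\delta>0$, such that
\begin{subequations}\label{S}
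\begin{gather}
Q\text{ is negative definite on }\operatorname{span}(X_1,\dots,X_k),\label{S1}\\
\text{the matrix }(\ell_\alpha(X_\beta))\text{ is invertible},\label{S2}\\
\mathcal E(\chi')>\mathcal E(\chi)\text{ for all partitions with }\pi(\chi')=0,\ 0<\|\chi'-\chi\|_{L^2}\leq\delta.\label{S3}
\end{gather}
\end{subequations}

\begin{theorem}\label{thB}
Assume \eqref{W}, and let $\chi$ be a saddle of index $k$. Then, for every small $\eps>0$, system \eqref{system} has a classical solution $v_\eps\in\mathcal H$ of Morse index $k$, such that $v_\eps\to\chi$ in energy, and $e_\eps(v_\eps)\,dx\rightharpoonup\mu$. If $M=\R^d$, then $v_\eps(x)\to0$ exponentially as $|x|\to\infty$.
\end{theorem}

\begin{proof}
We need two lemmas. The first one is known (cf. \cite{LS}), and we include its short proof. We write $du\otimes du=\sum_{p=1}^mdu^p\otimes du^p$.

\begin{lemma}\label{equi}
If $u_\eps\to\chi$ in energy, then $\frac1\eps W(u_\eps)\,dx\rightharpoonup\frac12\mu$ and $\eps\,du_\eps\otimes du_\eps\,dx\rightharpoonup\nu\otimes\nu\,\mu$.
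\end{lemma}

\begin{proof}
Baldo's lower bound and the convergence of the total mass give $e_\eps(u_\eps)\,dx\rightharpoonup\mu$. Thus, along a subsequence, the two limits have the form $b\mu$ and $S\mu$, with $S\geq0$ and $b+\frac12\operatorname{tr}S=1$. Let $\varphi_i$ be the distance to $a_i$ for the length $\int\sqrt{2W(\gamma)}|\gamma'|$, truncated at $\max_j\sigma_{ij}$. For every smooth field $Y$ and $t>0$,
\[
|\partial_Y\varphi_i(u_\eps)|\leq\frac t\eps W(u_\eps)+\frac\eps{2t}|\partial_Yu_\eps|^2.
\]
Since $\varphi_i(\chi)$ jumps by $\sigma_{ij}$ across $\Sigma_{ij}$, we obtain $|\langle Y,\nu\rangle|\leq tb+\frac1{2t}S(Y,Y)$ $\mu$-a.e. Letting $Y$ and $t$ vary in countable dense sets, we get
\[
1\leq\sqrt{2b\,S(\nu,\nu)}\leq b+\tfrac12S(\nu,\nu)\leq b+\tfrac12\operatorname{tr}S=1.
\]
Hence $b=\frac12$ and $S=\nu\otimes\nu$. \qed
\end{proof}

A diffeomorphism which stretches the transition layer has an additional cost, computed by Le \cite{Le} in the scalar case. The second lemma makes this cost small. We write $X_\xi=\sum_{\beta\leq k}\xi_\beta X_\beta$.

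\begin{lemma}\label{adapt}
The fields $X_1,\dots,X_k$ in \eqref{S} can be chosen so that
\begin{equation}\label{neg}
Q(X_\xi)+\int\langle\nabla_\nu X_\xi,\nu\rangle^2d\mu<0,\qquad\forall\xi\neq0.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal Z$ be the closure in $L^2(\mu)$ of the space of pairs $(Y,\nabla Y)$, where $Y$ is smooth (or, equivalently, $C^1$) and compactly supported in the interior of $M$. Take such a field $Y$, a function $\rho\in C^1(M)$, and $\theta\in C_c^\infty(\R)$ with $\theta(0)=0$, $\theta'(0)=1$. As $s\to0$, the fields $s\,\theta(\rho/s)Y$ tend to $0$ uniformly, while their derivatives remain bounded and tend to $1_{\{\rho=0\}}Y\otimes d\rho$ at every point. So $(0,1_{\{\rho=0\}}Y\otimes d\rho)\in\mathcal Z$. By density, this remains true for every bounded Borel field $Y$ with compact support. Now $\Sigma$ is covered, up to a null set, by countably many sets $\{\rho=0,\ d\rho\neq0\}$, on which $d\rho$ is $\mu$-a.e. parallel to $\nu$. Therefore $(0,Y\otimes\nu)\in\mathcal Z$ for all $Y\in L^2(\mu)$.

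We add to each $X_\beta$, $\beta\leq k$, a smooth field $Y_\beta$ with $(Y_\beta,\nabla Y_\beta)$ close to $(0,-\nabla_\nu X_\beta\otimes\nu)$. This makes the integral in \eqref{neg} as small as we wish. In view of \eqref{Q}, it changes $Q(X_\xi)$ and $\ell_\alpha(X_\beta)$ arbitrarily little. \qed
\end{proof}

\emph{Step 1: concavity.} Let $\Psi_\xi=\Phi_1^{X_\xi}$ and $T_\xi u=u\circ\Psi_\xi^{-1}$. Let $j_\xi$ be the Jacobian of $\Psi_\xi$, and $|\cdot|_\xi$ the norm of covectors for the metric $\Psi_\xi^*g$. Then
\[
G_\eps(u,\xi):=E_\eps(T_\xi u)=\int_M\Big(\frac\eps2|du|_\xi^2+\frac1\eps W(u)+P(u)\Big)j_\xi\,dx
\]
has the regularity required in Theorem \ref{thA}. The coefficients being smooth in $(x,\xi)$, Lemma \ref{equi} shows that
\begin{equation}\label{C2}
u_\eps\to\chi\text{ in energy}\quad\Longrightarrow\quad G_\eps(u_\eps,\cdot)\to G_0\text{ in }C^2_{loc}(\R^k),
\end{equation}
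where
\[
G_0(\xi)=\int\frac{1+|\nu|_\xi^2}2\,j_\xi\,d\mu+\int_MP(\chi)j_\xi=\mathcal E(T_\xi\chi)+\frac12\int(1-|\nu|_\xi)^2j_\xi\,d\mu.
\]
Here we used that $\Psi_\xi$ multiplies the area element of $\Sigma$ by $|\nu|_\xi\, j_\xi$. Since $|\nu|_\xi=1-\langle\nabla_\nu X_\xi,\nu\rangle+O(|\xi|^2)$, we have $\nabla G_0(0)=0$, and $D^2G_0(0)$ is the quadratic form in \eqref{neg}. We fix a closed ball $B$ centered at $0$ on which $D^2G_0$ is negative definite, and set $J_\eps(u)=\max_BG_\eps(u,\cdot)\geq E_\eps(u)$.

Let $w_\eps\to\chi$ in energy. By \eqref{C2}, $J_\eps(w_\eps)\to G_0(0)=\mathcal E(\chi)$. We choose $K_\eps\to\infty$ so slowly that $K_\eps|\pi(w_\eps)|^2\to0$.

\emph{Step 2: minimization.} Our claim is that $J_\eps+K_\eps|\pi|^2$ has a minimizer $u_\eps$ in the class
\[
\mathcal A=\{u\in\mathcal H:\|u-\chi\|_{L^2}\leq\delta\},
\]
and that $u_\eps\to\chi$ in energy.

Suppose first that $M$ is compact. Then $J_\eps$ is coercive on $\mathcal A$, and it is weakly lower semicontinuous as a supremum of such functionals, while $\pi$ is weakly continuous. So $u_\eps$ exists, and comparison with $w_\eps$ gives
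\begin{equation}\label{upper}
\limsup_{\eps\to0}\big(E_\eps(u_\eps)+K_\eps|\pi(u_\eps)|^2\big)\leq\mathcal E(\chi).
\end{equation}
Any limit $\chi'$ provided by Baldo's theorem satisfies $\|\chi'-\chi\|_{L^2}\leq\delta$, $\pi(\chi')=0$ and $\mathcal E(\chi')\leq\mathcal E(\chi)$. By \eqref{S3} we have $\chi'=\chi$, and the claim follows.

When $M=\R^d$, we fix a large cube $D$, made of unit lattice cubes, whose interior contains the supports of $\chi$, of $X_1,\dots,X_k$ and of the functions $\psi_\alpha(\cdot,z)$. Choose $\rho>0$ such that $P=0$ and $W(u)\geq c|u|^2$ for $|u|\leq2\rho$, and set $\theta(u)=\min\{1,(|u|/\rho-1)^+\}$. For $u\in\mathcal A$, the function $\theta(u)$ vanishes outside $D$, except on a set of measure at most $\delta^2/\rho^2$. We may take $\delta$ small. Then, on each unit cube $C$ outside $D$, the H\"older and Sobolev--Poincar\'e inequalities give
\[
\int_C\theta(u)\leq c_1\delta^{2/d}\int_C|\nabla\theta(u)|\leq c_2\delta^{2/d}\int_Ce_\eps(u).
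\]
Since $|P|\leq c_3\theta$ and $|u|^2\leq c_3(W(u)+\theta(u))$, we get for small $\delta$ and all $\eps\leq1$:
\begin{equation}\label{ext}
\int_C\big(e_\eps(u)+P(u)\big)\geq\frac12\int_Ce_\eps(u)\geq c_4\int_C|u|^2.
\end{equation}
Thus the energy outside $D$ is a sum of nonnegative weakly lower semicontinuous terms, and $u_\eps$ exists as before. Applying Baldo's theorem on larger and larger cubes, we find again that every $L^2_{loc}$ limit is $\chi$. By \eqref{upper}, the energy outside $D$ then tends to $0$. In view of \eqref{ext}, the convergence holds in $L^2(\R^d)$.

\emph{Step 3: the Lagrange multipliers.} For small $\eps$, the minimizer $u_\eps$ is an interior point of $\mathcal A$, so (\textbf{H1}) holds. By \eqref{C2}, (\textbf{H2}) holds as well, with a maximum point $\xi_\eps\to0$. The maps $v_\eps=T_{\xi_\eps}u_\eps$ converge to $\chi$ in energy.

By \eqref{EL}, $v_\eps$ is a weak solution of \eqref{system} with an additional term, which is a smooth compactly supported function of $(x,v_\eps(x))$. Elliptic regularity gives $v_\eps\in C^2(M)$. When $M=\R^d$, the local estimates also give $v_\eps\to0$ at infinity, and then by \eqref{W3}, $v_\eps$ and its first two derivatives decay exponentially. Hence (\textbf{H3}) holds, with $S^\beta_tv=v\circ\Phi^{X_\beta}_{-t}$.

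Finally, we have $T_{\xi_\eps}^{-1}z_\beta=-du_\eps(X_\beta^\eps)$, where $X^\eps_\beta=(d\Psi_{\xi})^{-1}\partial_{\xi_\beta}\Psi_\xi|_{\xi=\xi_\eps}$ for $\beta\leq k$, and $X^\eps_\beta=\Psi_{\xi_\eps}^*X_\beta$ for $\beta>k$. These fields are tangent to $\partial M$ and converge to $X_\beta$ in $C^1_{loc}$. Integrating by parts, we obtain
\[
D\pi_\alpha(u_\eps)T_{\xi_\eps}^{-1}z_\beta=\int_M\dv\big(\psi_\alpha(\cdot,z)X^\eps_\beta\big)\big|_{z=u_\eps(x)}dx\longrightarrow\ell_\alpha(X_\beta).
\]
So (\textbf{H4}) follows from \eqref{S2}, and Theorem \ref{thA} completes the proof. \qed
\end{proof}

\subsection{Nondegenerate soap films}\label{sec:films}

In this subsection $M$ is closed. A partition $\chi$ is a \emph{$\Lambda$-minimizer} if
\begin{equation}\label{Lmin}
\mathcal E(\chi)\leq\mathcal E(\chi')+\Lambda\,|\{\chi'\neq\chi\}|\quad\text{for every partition }\chi'.
\end{equation}
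We call $\chi$ a \emph{Plateau partition} if it is stationary, it is a $\Lambda$-minimizer for some $\Lambda>0$, and we are in one of the following cases.
\begin{itemize}
\item[(a)] $d\leq3$, and the $\sigma_{ij}$ are all equal.
\item[(b)] $d$ is arbitrary, the $\sigma_{ij}$ are all equal, and every tangent cone of $\Sigma$ is a hyperplane or a union of three half-hyperplanes.
\item[(c)] $d=2$, there are three wells, and the $\sigma_{ij}$ satisfy the strict triangle inequalities.
\end{itemize}

\begin{remark}
Condition \eqref{Lmin} is not a stability assumption. It holds for every soap film, that is, for every partition which minimizes $\mathcal E$ in small balls. Indeed, given $\chi'$, cut $M$ along finitely many small spheres, chosen by the coarea formula to meet $\{\chi'\neq\chi\}$ in a set of area at most $C|\{\chi'\neq\chi\}|$. Then replace $\chi$ by $\chi'$ in one piece at a time, and add the resulting inequalities.

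It also holds, for the above surface tensions, when $\chi$ is stationary and consists of smooth sheets meeting along smooth triple junctions. In that case there are Lipschitz fields $p_i$ with $|p_i-p_j|\leq\sigma_{ij}$ on $M$, and $p_i-p_j=\sigma_{ij}\nu_{ij}$ on $\Sigma_{ij}$ (cf. \cite{LM}). Near a junction one takes the vertices of a rotating triangle with sides $\sigma_{ij}$, and its centroid for the absent phases; the local choices are glued by a partition of unity. Now \eqref{Lmin} follows from the inequality $\sum_i\int_{\Omega_i'}\dv p_i\leq\mu'(M)$, which is an equality for $\chi'=\chi$.
\end{remark}

We use two facts from regularity theory.
\begin{itemize}
\item[(\textbf{R1})] Let $\chi$ be a Plateau partition, and let $\chi^n\to\chi$ in $L^2$ be $\Lambda'$-minimizers, for a fixed $\Lambda'$. Then each $x\in M$ has a neighbourhood on which, for large $n$, there are charts $\Theta_n$ carrying $\chi^n$ to the tangent cone of $\chi$ at $x$. These charts and their inverses are bounded in $C^{1,\gamma}$, for some $\gamma>0$. The cone has $r\leq4$ chambers, and is linearly equivalent to the partition
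\begin{equation}\label{model}
\big(\{y_i=\max_jy_j\}\big)_{1\leq i\leq r}\quad\text{of}\quad\Big\{y\in\R^r:\sum y_i=0\Big\}\times\R^{d-r+1}.
\end{equation}
\item[(\textbf{R2})] The sheets of a Plateau partition are smooth up to the triple junctions, and $\nu_{ij}\in W^{1,q}(\Sigma_{ij})$ for some $q>\max\{2,d-1\}$.
\end{itemize}

In cases (a) and (b), (\textbf{R1}) is the $\eps$-regularity theorem of Taylor \cite{Taylor} and Simon \cite{Simon}; we refer to \cite{David,LeoM,CES} for the uniform statements. In case (c), the minimizing cones are lines and triods (cf. \cite{Morgan,SS}). Where a $\Lambda'$-minimizer is close to a line, the third phase is absent \cite{Leonardi}, and the interface is an arc of bounded curvature. Near a triple point of $\chi$, the partition $\chi^n$ must therefore have a triple point $x_n$. By the monotonicity formula, it is close to a triod in every small annulus centered at $x_n$. So it consists of three such arcs, meeting at the same angles as those of $\chi$, and (\textbf{R1}) follows.

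The smoothness in (\textbf{R2}) comes from the hodograph method of \cite{KNS}. The bound on $\nu_{ij}$ is only in question when $d=3$, at the finitely many tetrahedral points ($r=4$). Rescale to unit size an annulus of radius $s$ around such a point. There $\Sigma$ is $O(s^\gamma)$-close in $C^1$ to its tangent cone, and it is bounded in $C^3$ by the Schauder estimates for the hodograph system. Interpolation gives $|\nabla\nu_{ij}|\leq Cs^{\gamma/2-1}$, which suffices.

From now on $\Sigma_{ij}$ denotes the closed sheet, which is a $C^1$ hypersurface with corners. Stationarity implies Young's law
\begin{equation}\label{Young}
\sigma_{ij}\nu_{ij}+\sigma_{jp}\nu_{jp}+\sigma_{pi}\nu_{pi}=0\quad\text{on }\Sigma_{ij}\cap\Sigma_{jp}.
\end{equation}
Let $H^1(\Sigma)$ be the space of functions which are $H^1$ on each sheet, with equal traces on the triple junctions. Let $\mathcal X$ be the corresponding space of sections of $TM|_\Sigma$. By \eqref{Q}, $Q$ extends to a continuous form on $\mathcal X$. The \emph{index} of $\chi$ is the index of this form, and the \emph{Jacobi fields} are the elements of its kernel. We say that $\chi$ is \emph{nondegenerate} if every Jacobi field has the same normal components as a Killing field of $M$, possibly zero.

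\begin{theorem}\label{thC}
Assume \eqref{W}. A nondegenerate Plateau partition $\chi$ has a finite index $k$, and it is a saddle of index $k$. Consequently, for every small $\eps>0$ there is a solution $v_\eps$ of \eqref{system} of Morse index $k$, such that $v_\eps\to\chi$ in energy.
\end{theorem}

\begin{proof}
Let $\mathcal K$ be the space of families $h_{ij}=-h_{ji}\in H^1(\Sigma_{ij})$ such that $h_{ij}+h_{jp}+h_{pi}=0$ on the triple junctions. By \eqref{Young}, (\textbf{R2}) and the Sobolev inequality,
\[
\mathcal N:\mathcal X\to\mathcal K,\qquad(\mathcal NX)_{ij}=\sigma_{ij}\langle X,\nu_{ij}\rangle,
\]
is a bounded operator. Lemma \ref{lift} in the Appendix provides a linear operator $L:\mathcal K\to H^1(\Sigma)^{N+1}$ with $(Lh)_i-(Lh)_j=h_{ij}$ on $\Sigma_{ij}$.

At each point of $\Sigma$, the vectors $\sigma_{ij}\nu_{ij}$ are the edges of a nondegenerate simplex. So the linear system $\sigma_{ij}\langle Y,\nu_{ij}\rangle=\delta_{ip}-\delta_{jp}$ is solvable there. Given $\eta>0$, a partition of unity then yields smooth fields $Y_0,\dots,Y_N$ such that
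\begin{equation}\label{Y}
\omega^p_{ij}:=\sigma_{ij}\langle Y_p,\nu_{ij}\rangle-(\delta_{ip}-\delta_{jp})\quad\text{satisfies}\quad|\omega^p_{ij}|\leq\eta\text{ on }\Sigma_{ij}.
\end{equation}
We fix $\eta$ small, in terms of $N$ and of the norms of $L$, and set
\[
R:\mathcal K\to\mathcal X,\qquad Rh=\sum_p(Lh)_pY_p.
\]
The fields $Rh$ play the role that normal graphs play for a smooth hypersurface.

\begin{lemma}\label{slice}
Let $\chi^n\to\chi$ be $\Lambda'$-minimizers. Along a subsequence, there are vector fields $Z^n\to0$ in $W^{1,\infty}(M)$ with $Z^n|_\Sigma\in R(\mathcal K)$, such that $x\mapsto\exp_xZ^n(x)$ carries $\chi$ to $\chi^n$.
\end{lemma}

\begin{proof}
We may assume that the charts $\Theta_n$ of (\textbf{R1}) converge in $C^1$. Compose them with the coordinates $y_i$ in \eqref{model}, assign a very negative constant to the absent phases, and glue by a partition of unity. We obtain maps $f^n\to f$ in $C^1(M;\R^{N+1})$ such that
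\[
\Omega_i^n=\{f_i^n>\max_{j\neq i}f^n_j\},\qquad\Omega_i=\{f_i>\max_{j\neq i}f_j\}.
\]
The following properties hold in each chart, and are preserved by the gluing:
\begin{gather}
\nabla(f_j-f_i)=\lambda\,\sigma_{ij}\nu_{ij}\text{ on }\Sigma_{ij},\quad\text{with }0<\lambda\in C(\Sigma),\label{f1}\\
f_i-f_j\geq c\min\{1,\operatorname{dist}(\cdot,\Sigma_{ij})\}\text{ on }\Omega_i,\quad\text{with }c>0.\label{f2}
\end{gather}
The factor $\lambda$ is the same for all the sheets through a point, because \eqref{Young} is the only linear relation between the three normals.

Let $\tilde\lambda$ be smooth and uniformly close to $\lambda$. For $x\in\Sigma_{ij}$ and $\phi\in\R^{N+1}$, set
\[
F^n_{ij}(x,\phi)=\tilde\lambda(x)^{-1}(f^n_j-f_i^n)\Big(\exp_x\sum_p\phi_pY_p(x)\Big).
\]
By \eqref{Y} and \eqref{f1}, we have $|\partial_{\phi_p}F^n_{ij}-(\delta_{ip}-\delta_{jp})|\leq2\eta$ for small $\phi$ and large $n$. Moreover, $F^n_{ij}$ and its derivatives along $\Sigma_{ij}$ tend to $0$ uniformly as $n\to\infty$ and $\phi\to0$. For $h\in\mathcal K$ Lipschitz, define
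\[
(\mathcal T_nh)_{ij}(x)=h_{ij}(x)-F^n_{ij}(x,Lh(x)).
\]
This is again a Lipschitz element of $\mathcal K$. Recalling that $h_{ij}=(Lh)_i-(Lh)_j$ and that $\eta$ is small, we see that $\mathcal T_n$ is a $\frac12$-contraction for the supremum norm on the set $\{\|h\|_\infty\leq s_n\}$, where $s_n=2\|\mathcal T_n0\|_\infty\to0$. On this set we also have
\[
\|\nabla\mathcal T_nh\|_\infty\leq\tfrac12\|\nabla h\|_\infty+t_n,\qquad\text{with }t_n\to0.
\]
So $\mathcal T_n$ has a fixed point $h^n$ in the complete set $\{\|h\|_\infty\leq s_n,\ \|\nabla h\|_\infty\leq2t_n\}$.

We extend $Rh^n$ to a field $Z^n\to0$ in $W^{1,\infty}(M)$. For large $n$, $\exp Z^n$ is a bi-Lipschitz homeomorphism of $M$. The maps $\tilde f^n=f^n\circ\exp Z^n$ converge to $f$ in $W^{1,\infty}$, and satisfy $\tilde f_i^n=\tilde f^n_j$ on $\Sigma_{ij}$. In view of \eqref{f2}, it follows that $\tilde f^n_i>\tilde f^n_j$ on $\Omega_i$ for all $j\neq i$. Thus $\exp Z^n$ maps each $\Omega_i$ into $\Omega^n_i$, which proves the lemma. \qed
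\end{proof}

Next, we choose the fields $X_\alpha$ and the functions $\psi_\alpha$. By Lemma \ref{second}, $\mathcal N$ is onto, and $Q(X)=\widetilde Q(\mathcal NX)$ for a form $\widetilde Q$ on $\mathcal K$ satisfying G\aa rding's inequality. So $\widetilde Q$ has a discrete spectrum with respect to the scalar product $(h,h')=\sum_{i<j}\sigma_{ij}^{-1}\int h_{ij}h'_{ij}\,dA$. Let $h^{(1)},\dots,h^{(k)}$ be orthonormal eigenfunctions for its negative eigenvalues, and let $h^{(k+1)},\dots,h^{(k+l)}$ be an orthonormal basis of its kernel. For $K$ large, the form $\frac12\widetilde Q(h)+K\sum_\alpha(h,h^{(\alpha)})^2$ is coercive on $\mathcal K$.

For $\alpha\leq k$, we take a smooth field $X_\alpha$ with $\mathcal NX_\alpha$ close to $h^{(\alpha)}$. For $\alpha>k$, nondegeneracy gives a Killing field with $\mathcal NX_\alpha=h^{(\alpha)}$. We also take $\psi_\alpha$ with $\psi_\alpha(\cdot,a_i)$ close to $(Lh^{(\alpha)})_i$ in $L^2(\Sigma)$, so that $\ell_\alpha(X)$ is close to $(\mathcal NX,h^{(\alpha)})$. Then \eqref{S1} and \eqref{S2} hold. Since $\mathcal NR$ is an isomorphism, we have in addition
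\begin{equation}\label{coer}
\tfrac12Q(Z)+K|\ell(Z)|^2\geq c\|Z\|^2_{H^1(\Sigma)},\qquad\forall Z\in R(\mathcal K).
\end{equation}

To prove \eqref{S3}, we show that $\chi$ is a strict local minimizer of $\mathcal F=\mathcal E+K|\pi|^2$. Write $\varrho(\chi')=|\{\chi'\neq\chi\}|$. Suppose by contradiction that there are partitions $\tilde\chi^n$ with $\mathcal F(\tilde\chi^n)\leq\mathcal F(\chi)$ and $0<r_n:=\varrho(\tilde\chi^n)\to0$. Let $\chi^n$ minimize $\mathcal F+2\Lambda|\varrho-r_n|$ among all partitions. By \eqref{Lmin},
\[
\mathcal F(\chi^n)+2\Lambda|\varrho(\chi^n)-r_n|\leq\mathcal F(\chi)\leq\mathcal F(\chi^n)+\Lambda\varrho(\chi^n).
\]
Hence $\mathcal F(\chi^n)\leq\mathcal F(\chi)$, and $\frac23r_n\leq\varrho(\chi^n)\leq2r_n$. Since the terms added to $\mathcal E$ are Lipschitz in $L^1$, the $\chi^n$ are $\Lambda'$-minimizers for a fixed $\Lambda'$. Let $Z^n$ be given by Lemma \ref{slice}. As $\chi^n\neq\chi$, we have $Z^n|_\Sigma\not\equiv0$.

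The area of the image of $\Sigma_{ij}$ under $\exp Z$ is the integral over $\Sigma_{ij}$ of a smooth function of $(Z,\nabla_\Sigma Z)$. The same is true of the signed weighted volumes swept out by the maps $\exp(tZ)$, $0\leq t\leq1$. Thus Taylor's formula and the stationarity of $\chi$ give
\[
\mathcal E(\chi^n)=\mathcal E(\chi)+\tfrac12Q(Z^n)+o\big(\|Z^n\|^2_{H^1(\Sigma)}\big),\qquad\pi(\chi^n)=\ell(Z^n)+O\big(\|Z^n\|_{H^1(\Sigma)}^2\big).
\]
By \eqref{coer}, $\mathcal F(\chi^n)>\mathcal F(\chi)$ for large $n$, which is a contradiction. \qed
\end{proof}

\begin{remark}
Let $P=0$. For a generic metric on a closed surface, all stationary geodesic nets are nondegenerate \cite{Staffa}. So, for equal surface tensions, every stationary partition with triple junctions is a limit of solutions. For an example in case (c), take three meridians of the round sphere $S^2$, meeting at the angles given by \eqref{Young}. With $w_{ij}=\langle X,\nu_{ij}\rangle$, we have $Q=\sum\sigma_{ij}\int_0^\pi(|w_{ij}'|^2-w_{ij}^2)$, with one linear constraint, the same at both poles. This form splits into one Dirichlet and two Neumann problems, so that its index is $2$ and its nullity is $3$. The three rotations account for the kernel, and Theorem \ref{thC} applies.
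\end{remark}

\subsection{Bubble clusters in $\R^d$, and the triple junction in the disk}

We now give examples where \eqref{S3} follows from an isoperimetric theorem. Let $q_0,\dots,q_N\in\R^{d+1}$ satisfy $|q_i-q_j|=1$ for $i\neq j$, and let the north pole $e$ satisfy $(q_i-q_0)\cdot e>0$ for $i\geq1$. A \emph{standard $N$-bubble} is, up to a similarity, the stereographic projection from $e$ of the partition of $S^d$ into the sets $\{y:q_i\cdot y=\min_jq_j\cdot y\}$. For $N=1$ it is a ball, and for $N=2$ it is the usual double bubble.

\begin{theorem}\label{thD}
Assume \eqref{W}, and let all the surface tensions be equal to $\sigma$.
\begin{itemize}
\item[(i)] Let $M=\R^d$, $1\leq N\leq\min\{4,d\}$, and $P(a_i)<0$ for $i\geq1$. For every small $\eps>0$, problem \eqref{ground} for the potential $W+\eps P$ has a solution $u_\eps\in H^1(\R^d;\R^m)$ of Morse index $N$, such that $u_\eps(\cdot/\eps)$ converges in energy to a standard $N$-bubble. If $N\geq2$, this solution is not radial.
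\item[(ii)] Let $M$ be the unit disk, $N=2$ and $P=0$. For every small $\eps>0$, the Neumann problem for \eqref{system} has a solution of Morse index $2$, and these solutions converge in energy to the partition into three equal sectors.
\end{itemize}
\end{theorem}

\begin{proof}
(i) After a dilation of $\R^d$, which multiplies $P$ by a constant, we can place the simplex so that $P(a_i)=-(d-1)\sigma(q_i-q_0)\cdot e$. Let $\chi$ be the corresponding bubble. Set $V=\frac12(1+|x|^2)$, so that the inverse stereographic projection is $y=(x/V,1-1/V)$. Writing $q_i-q_j=(n_{ij},\kappa_{ij})\in\R^d\times\R$, we have on $\Sigma_{ij}$:
\[
n_{ij}\cdot x+\kappa_{ij}(V-1)=0,\qquad\nu_{ij}=n_{ij}+\kappa_{ij}x,\qquad x\cdot\nu_{ij}=\kappa_{ij}V.
\]
The mean curvature $H_{ij}=(d-1)\kappa_{ij}$ satisfies $\sigma H_{ij}+P(a_i)-P(a_j)=0$, and the sheets meet at equal angles. So $\chi$ is stationary. Moreover,
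\[
\Delta_\Sigma V+(d-1)\kappa_{ij}^2V=d-1.
\]
As in \cite{MilN}, we use M\"obius fields. For $b$ in the $N$-dimensional space spanned by the $q_i-q_0$, let $X_b$ be the image in $\R^d$ of the conformal field $b-(b\cdot y)y$ of $S^d$, cut off far from the bubble. Its normal component is $b_{ij}V$, with $b_{ij}=b\cdot(q_i-q_j)$. Its flow preserves the angles, so the junctions never contribute to the first variation. Differentiating the mean curvature along the flow, we get for $b\neq0$:
\begin{equation}\label{mob}
Q(X_b)=-(d-1)\sigma\sum_{i<j}b_{ij}^2\int_{\Sigma_{ij}}V<0.
\end{equation}
The variation of $\sum_{i\geq1}b_{i0}|\Omega_i|$ along $X_b$ is $\sum_{i<j}b^2_{ij}\int_{\Sigma_{ij}}V>0$. Hence $b$ is mapped isomorphically to the variations of the $N$ volumes.

Let $\chi$ be supported in the ball $B_{\rho-1}$, and let $\zeta\in C_c^\infty(\R^d;[0,1])$ be equal to $1$ on $B_\rho$. For $1\leq\alpha\leq N$, we choose $\psi_\alpha$ with $\psi_\alpha(\cdot,a_i)=\delta_{\alpha i}\zeta$. We take Killing fields $X_{N+1},\dots,X_{N+l}$ whose normal components form a basis for those of all Killing fields, and functions $\psi_{N+1},\dots,\psi_{N+l}$ such that $(\ell_\alpha(X_\beta))_{\alpha,\beta>N}$ is invertible. Since isometries preserve volumes, \eqref{S2} holds. Furthermore, the isometric copies of $\chi$ form a manifold of dimension $l$, on which $\chi$ is an isolated zero of $\pi$.

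By \cite{HMRR,MilN}, standard $N$-bubbles are the unique minimizers of area for given volumes, up to isometries. Using the flows of the $X_b$, we see that the minimum of $\mathcal E$ is a Lipschitz function of the volumes, near those of $\chi$. Now let $\chi'$ be close to $\chi$, with $\pi(\chi')=0$ and $\mathcal E(\chi')\leq\mathcal E(\chi)$, and set $\upsilon(s)=|\{\chi'\neq0\}\setminus B_s|$. Fix a small $\eta>0$. If $\upsilon(\rho-1)$ is small enough, then $-\upsilon'(s)\leq\eta\,\upsilon(s)^{1-1/d}$ on a subset of positive measure of $(\rho-1,\rho)$, since otherwise $\upsilon^{1/d}$ would become negative. For almost every such $s$, the isoperimetric inequality applied outside $B_s$ gives
\[
\mathcal E(\chi')\geq\mathcal E(\chi'1_{B_s})+c\,\upsilon(s)^{1-1/d}\geq\mathcal E(\chi)-C\upsilon(s)+c\,\upsilon(s)^{1-1/d}.
\]
Thus $\upsilon(s)=0$, and $\chi'$ has the same volumes as $\chi$. It is therefore an isometric copy of $\chi$, and so $\chi'=\chi$. This proves \eqref{S3}, and Theorem \ref{thB} applies. When $N\geq2$, the solutions cannot be radial for small $\eps$, since their limit is not.

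(ii) Take instead $q_0,q_1,q_2$ orthogonal to $e$, and restrict the above construction to the southern hemisphere. The fields $X_b$ are tangent to the unit circle and preserve the right angles there, so \eqref{mob} still holds. By \cite{CR}, three equal sectors form the unique partition of the disk of least length into three equal areas, up to isometries. We conclude as in (i), with $\zeta=1$ and the rotation as Killing field. \qed
\end{proof}

Polynomial potentials are covered by the following version of our results.

\begin{corollary}
Theorems \ref{thB}, \ref{thC} and \ref{thD} remain true if \eqref{W2} is replaced by the condition $\nabla W(u)\cdot u>0$ for $|u|\geq R_0$.
\end{corollary}

\begin{proof}
We may assume that $B_{R_0}$ contains the wells and the support of $P$. Replace $W$ by $(1-\zeta)W+C\zeta|u|^2$, where $\zeta(|u|)$ increases from $0$ to $1$ on $[R_0,2R_0]$, and $C$ is large. The new potential satisfies both conditions. It has the same surface tensions, since the projection onto $\overline{B_{R_0}}$ does not increase the weighted length of curves. By the maximum principle applied to $|v_\eps|^2$, the solutions obtained take their values in $B_{R_0}$. \qed
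\end{proof}

\appendix
\section{The second variation of a Plateau partition}

We prove here the two linear results used in Theorem \ref{thC}, with the notation of Subsection \ref{sec:films}.

\begin{lemma}\label{lift}
There is a linear operator $L:\mathcal K\to H^1(\Sigma)^{N+1}$ such that $(Lh)_i-(Lh)_j=h_{ij}$ on $\Sigma_{ij}$, which is bounded for each of the norms $L^2$, $H^1$, $L^\infty$ and $W^{1,\infty}$. Moreover, the smooth vector fields of $M$ are dense in $\mathcal X$.
\end{lemma}

\begin{proof}
By a partition of unity, it suffices to consider the model \eqref{model}, the components of $Lh$ for the absent phases being set to zero. We treat the case $r=4$; the cases $r=2,3$ are similar and simpler. The set $\Sigma$ is the union of the twelve pieces $\{y_i=y_j\geq y_p\geq y_s\}$. Permutations of the coordinates identify them with a single wedge $O$, having two faces $\{y_j=y_p\}$ and $\{y_p=y_s\}$.

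An element $\phi$ of $H^1(\Sigma)^4$ thus becomes an $H^1$ map from $O$ to a finite dimensional space $\mathcal V$, whose traces on the two faces lie in certain subspaces $\mathcal V_1$ and $\mathcal V_2$. Likewise, an element of $\mathcal K$ becomes a map from $O$ to a space $\mathcal U$, with traces in subspaces $\mathcal U_1$ and $\mathcal U_2$. Taking the differences $\phi_i-\phi_j$ defines a linear map from $\mathcal V$ onto $\mathcal U$. It sends $\mathcal V_1$, $\mathcal V_2$ and $\mathcal V_1\cap\mathcal V_2$ onto $\mathcal U_1$, $\mathcal U_2$ and $\mathcal U_1\cap\mathcal U_2$ respectively. Indeed, numbers $h_{ij}$ satisfying $h_{ij}+h_{jp}+h_{pi}=0$ for all triples are of the form $\phi_i-\phi_j$.

Choose a basis of $\mathcal U_1\cap\mathcal U_2$, complete it to bases of $\mathcal U_1$ and of $\mathcal U_2$, and then to a basis of $\mathcal U$. Lifting each vector to the corresponding subspace of $\mathcal V$, we get a right inverse which maps $\mathcal U_1$ into $\mathcal V_1$ and $\mathcal U_2$ into $\mathcal V_2$. Applied pointwise on $O$, it defines $L$.

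In a basis of $\mathcal V$ adapted in the same way to $\mathcal V_1$ and $\mathcal V_2$, the trace conditions say that certain components vanish on certain faces. Hence Lipschitz functions are dense in $H^1(\Sigma)$. By extension and mollification, a Lipschitz function is a weak limit in $H^1(\Sigma)$ of smooth functions on $M$. The density follows from Mazur's lemma. \qed
\end{proof}

\begin{lemma}\label{second}
If $\eta$ in \eqref{Y} is small, then $\mathcal NR$ is an isomorphism of $\mathcal K$. Moreover, $Q(X)=\widetilde Q(\mathcal NX)$ for a continuous quadratic form $\widetilde Q$ on $\mathcal K$, which satisfies
\begin{equation}\label{Gard}
\widetilde Q(h)\geq c\|h\|^2_{H^1}-C\|h\|_{L^2}^2,\qquad\text{with }c>0.
\end{equation}
\end{lemma}

\begin{proof}
We have $(\mathcal NRh-h)_{ij}=\sum_p\omega^p_{ij}(Lh)_p$. By (\textbf{R2}), $\nabla\omega^p_{ij}\in L^q$, and the embedding $H^1\subset L^{2q/(q-2)}$ is compact on each sheet. Thus, for small $\eta$,
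\[
\|\mathcal NRh-h\|_{L^2}\leq\tfrac14\|h\|_{L^2},\qquad\|\mathcal NRh-h\|_{H^1}\leq\tfrac14\|h\|_{H^1}+C_\eta\|h\|_{L^2}.
\]
So $\mathcal NR-I$ has norm at most $\frac12$ for the norm $\|h\|_{H^1}+4C_\eta\|h\|_{L^2}$, and $\mathcal NR$ is invertible.

Next, we show that $Q(X,Y)=0$ whenever $\mathcal NY=0$. For smooth $X$ and $Y$, we have $Q(X,Y)=\partial_t\partial_s\mathcal E(\chi\circ\Phi^Y_{-s}\circ\Phi^X_{-t})|_{s=t=0}$, that is,
\[
Q(X,Y)=\frac d{dt}\Big|_{t=0}\sum_{i<j}\int_{\Sigma_{ij}}\Big(\sigma_{ij}\dv_\Sigma Y+\big(P(a_i)-P(a_j)\big)\langle Y,\nu_{ij}\rangle\Big)dA,
\]
where the integrals are computed for the metric $(\Phi^X_t)^*g$. By density, this identity holds for every $Y\in\mathcal X$. If $\mathcal NY=0$, then $Y$ is tangent to each sheet, and so its trace is tangent to the triple junctions. By the divergence theorem, each integral vanishes for all $t$. (Cutting off at distance $s$ from a tetrahedral point produces an error $O(\|Y\|_{L^2(\Sigma\cap B_{s})})$, which tends to $0$.) Since smooth fields $X$ are dense, $Y$ lies in the kernel of $Q$, and $\widetilde Q$ is well defined.

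To prove \eqref{Gard}, we first claim that for every $\theta>0$,
\begin{equation}\label{null}
\Big|\int\mathcal D(X)\,d\mu\Big|\leq\theta\|X\|^2_{H^1}+C_\theta\|X\|^2_{L^2},\qquad\forall X\in\mathcal X.
\end{equation}
We localize by means of smooth functions $\zeta_\alpha$ with small supports and $\sum\zeta_\alpha^2=1$. On each support we use a $C^1$ chart, with differential close to an isometry, which carries $\Sigma$ to a tangent cone. Both operations produce errors allowed by \eqref{null}. It is thus enough to check that the integral vanishes on such a cone, for smooth compactly supported $X$. On a flat sheet, $\mathcal D(X)$ is the divergence of $X^\top\dv_\Sigma X^\top-\nabla_{X^\top}X^\top$, where $X^\top$ is the tangential part of $X$. The flux of this field through a junction $\Gamma$, with conormal $\mathbf n$, is
\[
\int_\Gamma\big\langle\mathbf n,\ X\dv_\Gamma X-\nabla_{X^\Gamma}X\big\rangle,
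\]
where $X^\Gamma$ is the part of $X$ tangent to $\Gamma$. This expression is linear in $\mathbf n$. By \eqref{Young}, the weighted sum of the three conormals vanishes, and \eqref{null} follows.

Finally, for $X=Rh$ and a unit vector $\tau$ tangent to $\Sigma_{ij}$, we have
\[
\sigma_{ij}\langle\nabla_\tau X,\nu_{ij}\rangle=\partial_\tau h_{ij}+\sum_p\omega^p_{ij}\,\partial_\tau(Lh)_p+O(|Lh|).
\]
Together with \eqref{Q} and \eqref{null}, this gives $Q(Rh)\geq c\|h\|_{H^1}^2-C\|h\|^2_{L^2}$. Since $h$ and $\mathcal NRh$ have equivalent norms, both in $H^1$ and in $L^2$, we obtain \eqref{Gard}. \qed
\end{proof}

\end{document}
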